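\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\jcal}{\mathcal{J}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\tM}{\tilde{M}}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{lem}{{\sc Lemma}}[section]
\newtheorem{prop}[lem]{{\sc Proposition}}

\title[Poincar\'e series and the Severi inequality]{Poincar\'e series in two variables and the Severi inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M=\tM/\Gamma$ be a smooth projective surface with generically large fundamental group $\Gamma$, containing no rational curve of canonical degree at most $4$. Using Poincar\'e series of products of two Szeg\H{o} kernels of $\tM$, we prove the sharp inequality $K_M^2\geq 4\chi(\ocal_M)$. This extends the Severi inequality from abelian to arbitrary groups. We deduce Reid's conjecture on the fundamental groups of surfaces with $K^2<4\chi$ for all surfaces without such rational curves, and the inequality $e\geq 2|\tau|$ between the Euler number and the signature of an aspherical projective surface.
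\end{abstract}

\maketitle

Let $M$ be a smooth complex projective surface, with universal cover $\tM$ and fundamental group $\Gamma$, and let $(L,h)\to M$ be a positive Hermitian line bundle. Lu and Zelditch \cite{LZ} proved that for large $N$ the Szeg\H{o} kernel of $L^N$ is the Poincar\'e series of the Szeg\H{o} kernel of $\tM$. From the off-diagonal decay of the latter they also recovered Napier's theorem \cite{N} that $\tM$ is holomorphically convex with respect to $L^N$. Their motivation was Koll\'ar's book \cite{K}, one of whose aims is to find out what sections on $\tM$ say about the numerical invariants of $M$. The purpose of this article is to show that Poincar\'e series in \emph{two} points of $\tM$ give a sharp inequality between the Chern numbers of $M$. Holomorphic convexity of $\tM$ in the ordinary sense can fail \cite{O}, and it is not used.

We fix some notation. We write $K$ for the canonical class, $\Omega$ for the cotangent bundle, $\chi=\chi(\ocal_M)$ and $c_2=c_2(M)$. Noether's formula reads $12\chi=K^2+c_2$. A rational curve is an irreducible curve, possibly singular, with normalization $\PP^1$. The \emph{canonical degree} of a curve $C$ is $K\cdot C$. Following \cite{K}, $\Gamma$ is \emph{generically large} if it is infinite and no compact curve passes through a very general point of $\tM$. For a surface this means that $\tM$ is noncompact and contains only countably many compact irreducible curves.

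Our main result is the following.

\begin{maintheo}\label{SEVERI}
Suppose that $\Gamma$ is generically large and that $M$ contains no rational curve of canonical degree at most $4$. Then
$$K^2\geq 4\chi,\qquad\text{or equivalently}\qquad c_2\leq 2K^2.$$
\end{maintheo}

Equality holds for double covers of abelian surfaces (\S\ref{EXAMPLE}). For minimal surfaces of maximal Albanese dimension, $K^2\geq4\chi$ is the Severi inequality. It was proved by Manetti \cite{Man} when $K$ is ample and by Pardini \cite{P} in general; see also Xiao \cite{X} for fibred surfaces. Manetti works with two holomorphic one-forms, and Pardini with the \'etale covers induced by multiplication on the Albanese variety. Neither is available in Theorem \ref{SEVERI}, since an infinite $\Gamma$ need not have any nontrivial finite quotient \cite{HW}.

The first application concerns a conjecture made by Reid in 1979 (\cite{R}; see also \cite[Chapter VII]{BHPV}). It predicts that the fundamental group of a minimal surface of general type with $K^2<4\chi$ is either finite or commensurable with that of a curve. For the algebraic fundamental group, this is known when $K^2<3\chi$ by work of Horikawa, Reid and Xiao; we refer to \cite{MP} for an account. It also follows from \cite{P,X} when a finite \'etale cover of $M$ is irregular. To our knowledge these were the only general cases. We prove the topological form of the conjecture in the whole range, under the same condition on rational curves.

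\begin{maintheo}\label{REID}
Let $M$ be a surface of general type with $K^2<4\chi$ which contains no rational curve of canonical degree at most $4$. Then either $\Gamma$ is finite, or $M$ fibres over a curve and $\Gamma$ is an extension of the orbifold fundamental group of that curve by a finite group.
\end{maintheo}

The second application is topological. Let $e$ and $\tau$ be the Euler number and the signature of $M$. The Gromov--L\"uck inequality $e\geq|\tau|$ is expected for all closed aspherical four-manifolds. Albanese, Di Cerbo and Lombardi \cite{ADL} sharpened it for complex surfaces and connected the problem with Reid's conjecture; see also \cite{DP}. Aspherical surfaces contain no rational curves, so here no extra hypothesis is needed.

\begin{maintheo}\label{ASPH}
Every aspherical smooth projective surface satisfies $e\geq 2|\tau|$.
\end{maintheo}

The proof of Theorem \ref{SEVERI} takes place on $W=(\tM\times\tM)/\Gamma$, which contains $M$ as the diagonal. Poincar\'e series give a line bundle on $W$ with infinitely many independent sections on every noncompact subvariety. Generic largeness says that $W$ has no compact hypersurface. From these two facts we derive a sign for the cube of an exceptional divisor (Proposition \ref{CUBE}), which we use twice. A weighted blow-up along a curve shows that $\Omega\otimes K$ is nef. The blow-up of the diagonal shows that the square of the tautological class $\xi$ on the bundle of tangent lines is nonnegative on nef classes. The theorem follows because $\xi^2\cdot(\xi+K)=2K^2-c_2$.

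Several ingredients have precedents. Lemma \ref{INFINITE} is a two-variable version of the proof of Napier's theorem in \cite{LZ}. Lemma \ref{NEG} is Zariski's lemma combined with the principle that an abundance of sections forces compact divisors to be negative. That principle underlies the weak Lefschetz theorems of Nori \cite{No}, Campana \cite{Ca2} and Napier--Ramachandran \cite{NR}. For hyperbolic curves, expansions along the diagonal of $W$ were studied by Adachi \cite{Ad}. Poincar\'e series were used to produce holomorphic tensors in \cite{BC}, and relative Poincar\'e series of Szeg\H{o} kernels appear in \cite{ILMM}.

We do not prove Reid's conjecture in full. The condition on rational curves, which in particular excludes $(-2)$-curves, is used only in Lemma \ref{COMPACT}, and we have not been able to remove it. Since $K^2$, $\chi$ and $\Gamma$ are deformation invariants, a counterexample to the conjecture would have to contain such a curve in every one of its deformations.

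\section{Szeg\H{o} kernels and Poincar\'e series in two variables}

In this section we construct the sections used in the proof and describe the extremal example. Here $\Gamma$ is only assumed to be infinite.

\subsection{Agmon estimates}
Give $M$ the K\"ahler metric defined by the curvature of $h$, and let $d$ be the distance on $\tM$. Let $\tilde\Pi_N(x,y)$ be the kernel of the orthogonal projection onto the $L^2$ holomorphic sections of the lift $\tilde L^N$. There are constants $C,c,\beta>0$ such that, for all large $N$ and all $x,y\in\tM$,
\begin{equation}\label{AGMON}
|\tilde\Pi_N(x,y)|\leq CN^2e^{-\beta\sqrt N\,d(x,y)},\qquad |\tilde\Pi_N(x,x)|\geq cN^2.
\end{equation}
These are the Agmon estimate and the leading term of the diagonal expansion; see \cite{MM,LZ}.

The number of $\gamma\in\Gamma$ with $d(\gamma x,y)\leq r$ grows at most exponentially in $r$, uniformly in $x$ and $y$. Also, $d(\gamma x,x)$ has a positive lower bound for $\gamma\neq1$. Hence
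\begin{equation}\label{SUMS}
\sup_{x,y}\sum_{\gamma\in\Gamma}e^{-t\,d(\gamma x,y)}<\infty\ \text{ for large }t,\qquad
\lim_{t\to\infty}\ \sup_x\sum_{\gamma\neq1}e^{-t\,d(\gamma x,x)}=0.
\end{equation}

\subsection{The space of pairs}
Let $\Gamma$ act diagonally on $\tM\times\tM$, and put
$$W=(\tM\times\tM)/\Gamma.$$
This is a covering space of $M\times M$. The first projection $p:W\to M$ is a fibre bundle with fibre $\tM$. The diagonal gives a section $\Delta\cong M$ of $p$, with conormal bundle $\Omega$. The function $\rho([x,y])=d(x,y)$ is continuous and proper on $W$.

Let $\lcal$ be the pull-back of $L^N\boxtimes L^N$ to $W$. Given $a,b\in\tM$, choose unit vectors in the fibres of $\tilde L^N$ at $a$ and $b$, so that $\tilde\Pi_N(\cdot,a)$ and $\tilde\Pi_N(\cdot,b)$ become holomorphic sections. Define
\begin{equation}\label{SERIES}
F_{a,b}(x,y)=\sum_{\gamma\in\Gamma}\tilde\Pi_N(\gamma x,a)\,\tilde\Pi_N(\gamma y,b).
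\end{equation}
For large $N$ the series converges locally uniformly by \eqref{AGMON} and \eqref{SUMS}, and it defines a holomorphic section of $\lcal$ over $W$.

\begin{lem}\label{INFINITE}
Fix $N$ sufficiently large. If $Z\subset W$ is not relatively compact, then the restrictions to $Z$ of the sections in $H^0(W,\lcal)$ span an infinite dimensional space.
\end{lem}

\begin{proof}
Separating the term $\gamma=1$ in \eqref{SERIES} gives
$$|F_{a,b}(a,b)|\geq c^2N^4-C^2N^4\sum_{\gamma\neq1}e^{-\beta\sqrt N\,d(\gamma a,a)}\geq\tfrac12c^2N^4$$
for large $N$, uniformly in $a$ and $b$. The triangle inequality gives
$$d(\gamma x,a)+d(\gamma y,b)\geq|d(x,y)-d(a,b)|.$$
We use half of the exponent in \eqref{AGMON} for this inequality and the other half to sum the series. For fixed large $N$ we obtain
$$|F_{a,b}(x,y)|\leq C'e^{-|d(x,y)-d(a,b)|}.$$

Since $\rho$ is unbounded on $Z$, for any $k$ we can choose points $[a_i,b_i]\in Z$, $1\leq i\leq k$, at which the values of $\rho$ are as far apart as we wish. In unit frames the matrix $\big(F_{a_i,b_i}(a_l,b_l)\big)$ is then strictly diagonally dominant, hence invertible.
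\end{proof}

We keep this $N$ from now on. We shall use the lemma in the following form: if $V$ is a noncompact complex space and $V\to W$ is a proper holomorphic map, then the pull-back of $\lcal$ has an infinite dimensional space of sections on $V$. Such pull-backs are again denoted by $\lcal$.

\subsection{The tautological class}
Let $\pi:P\to M$ be the bundle of tangent lines, and let $\xi$ be the dual of the tautological line bundle, so that $\pi_*\xi^{\otimes j}=S^j\Omega$. We write $K$ also for $\pi^*K$, and use additive notation in intersection numbers. The relation $\xi^2-K\xi+c_2=0$ gives
\begin{equation}\label{CHERN}
\xi^2\cdot K=K^2,\qquad \xi^3=K^2-c_2.
\end{equation}
A vector bundle on a smooth projective curve is \emph{nef} if every quotient line bundle of every finite pull-back has nonnegative degree. The class $\xi+K$ has degree $1$ on the fibres of $\pi$. It is therefore nef if and only if $\nu^*(\Omega\otimes K)$ is nef for every nonconstant map $\nu:B\to M$ from a smooth projective curve.

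We remark that Lemma \ref{INFINITE} already yields nonzero sections of $\lcal$ vanishing to arbitrarily high order $j$ along $\Delta$. Their leading terms are nonzero sections of $S^j\Omega\otimes L^{2N}$. Thus $\xi$ is pseudoeffective whenever $\Gamma$ is infinite, and the same argument works in any dimension. When $\Gamma$ has an infinite linear representation, there are even untwisted symmetric differentials \cite{BKT}.

\subsection{Double covers of abelian surfaces}\label{EXAMPLE}
Let $H$ be an ample class on an abelian surface $A$, and let $M\to A$ be a double cover branched along a smooth curve in $|2H|$. The ramification curve $R$ is a canonical divisor, and
$$K^2=2H^2,\qquad\chi=\tfrac12H^2.$$
Since $M$ is finite over $A$, it has no rational curves and $\tM$ has no compact curves. So Theorem \ref{SEVERI} is sharp.

The relative cotangent sheaf $\ocal_R(-R)$ is a quotient of $\Omega|_R$ of degree $-K\cdot R$. Thus $\Omega$ is not nef, and the twist by $K$ in Proposition \ref{TWIST} below cannot be replaced by a smaller multiple of $K$.

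\section{Proof of Theorem \ref{SEVERI}}

Throughout this section $\Gamma$ is generically large.

The spaces below are noncompact, but all intersection numbers contain a factor which is a Cartier divisor with compact support. Such a divisor has a class in cohomology with compact supports. A product containing it can therefore be evaluated on the fundamental class of any closed analytic subspace of the right dimension, and the projection formula holds for proper maps. A line bundle is \emph{nef on} a compact analytic set if it has nonnegative degree on every curve in that set.

\subsection{Negativity of compact divisors}
In the next two statements $n$ is $2$ or $3$. The line bundle $S$ plays no role when $n=2$.

\begin{lem}\label{NEG}
Let $V$ be a connected complex manifold of dimension $n$, with a line bundle $\lcal$ such that $\dim H^0(V,\lcal)=\infty$. Let $Y_1,\dots,Y_q$ be distinct compact irreducible hypersurfaces, and let $S$ be a line bundle on $V$ which is nef on each of them. Then
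$$S^{n-2}\cdot\Big(\sum_ia_iY_i\Big)^2\leq0$$
for all real numbers $a_i$.
\end{lem}

\begin{proof}
Put $A_{ik}=S^{n-2}\cdot Y_i\cdot Y_k$ and $b_i=S^{n-2}\cdot\lcal\cdot Y_i$. The matrix $(A_{ik})$ is symmetric, and $A_{ik}\geq0$ for $i\neq k$.

Fix an integer $J>0$. Each space $H^0(Y_i,\lcal(-lY_i)|_{Y_i})$ is finite dimensional. So the sections of $\lcal$ which vanish to order at least $J$ along every $Y_i$ form a subspace of finite codimension. Choose a nonzero section $F$ in it, and let $j_i\geq J$ be its order along $Y_i$. The effective divisor $\operatorname{div}F-\sum_kj_kY_k$ does not contain $Y_i$, so it restricts to an effective divisor on $Y_i$. Hence
$$\sum_kA_{ik}j_k\leq b_i\qquad(1\leq i\leq q).$$
It follows that
\begin{align*}
\sum_{i,k}A_{ik}a_ia_k
&=\sum_i\frac{a_i^2}{j_i}\sum_kA_{ik}j_k-\sum_{i<k}A_{ik}j_ij_k\Big(\frac{a_i}{j_i}-\frac{a_k}{j_k}\Big)^2\\
&\leq\frac1J\sum_i|b_i|\,a_i^2.
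\end{align*}
Now let $J\to\infty$.
\end{proof}

The key step is to apply this lemma on the zero set of a section which vanishes to high order.

\begin{prop}\label{CUBE}
Let $V$ be a noncompact, reduced and irreducible complex space of dimension $n+1$, with a proper holomorphic map to $W$. Let $D$ be an effective Cartier divisor on $V$ whose support $G$ is compact and irreducible. Assume that $G$ is the only compact irreducible hypersurface of $V$. If $S$ is a line bundle on $V$ which is nef on $G$, then
$$S^{n-2}\cdot D^3\geq0.$$
\end{prop}

\begin{proof}
Write $[D]=\mu[G]$ as cycles, with $\mu>0$, and fix $J>0$. By Lemma \ref{INFINITE}, $H^0(V,\lcal)$ is infinite dimensional. Since $D$ is compact, there is a nonzero section $F$ of $\lcal(-JD)$. Viewed as a section of $\lcal$, it has the cycle of zeros
$$j\,G+\sum_\alpha m_\alpha H_\alpha,\qquad j\geq J,\quad m_\alpha>0.$$
Here the $H_\alpha$ are irreducible hypersurfaces different from $G$, and only finitely many of them meet $G$. Intersecting with $S^{n-2}\cdot D^2$, we get
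\begin{equation}\label{SPLIT}
S^{n-2}\cdot D^2\cdot\lcal=\frac j\mu\,S^{n-2}\cdot D^3+\sum_\alpha m_\alpha\,S^{n-2}\cdot D^2\cdot H_\alpha.
\end{equation}

Let $H'\to H_\alpha$ be a resolution of singularities. By hypothesis $H_\alpha$ is noncompact. So $H'$ is a connected noncompact manifold of dimension $n$, and it is proper over $W$. By Lemma \ref{INFINITE}, $\dim H^0(H',\lcal)=\infty$. The pull-back of $D$ to $H'$ is a divisor with compact support. Its components map into $G$, so the pull-back of $S$ is nef on them. Lemma \ref{NEG} and the projection formula give
$$S^{n-2}\cdot D^2\cdot H_\alpha\leq0.$$

Therefore \eqref{SPLIT} implies
$$S^{n-2}\cdot D^3\geq\frac\mu j\,S^{n-2}\cdot D^2\cdot\lcal.$$
The intersection number on the right does not depend on $J$, and $j\geq J$. Letting $J\to\infty$ proves the proposition.
\end{proof}

\subsection{There are no compact hypersurfaces}
Let $\nu:B\to M$ be either the identity of $M$ or a nonconstant map from a smooth connected projective curve. Let $\tilde B$ be a connected component of $B\times_M\tM$, with its map $\tilde\nu:\tilde B\to\tM$. The map $\tilde\nu$ is proper. If $B$ is a curve, its image is an irreducible component of the preimage of $\nu(B)$.

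Put $W_B=B\times_MW$, the fibre product being taken with respect to $p$. This is a connected manifold, proper over $W$, and a fibre bundle over $B$ with fibre $\tM$. It is covered by $\tilde B\times\tM$.

\begin{lem}\label{NOCOMPACT}
If $\tilde B$ is noncompact, then $W_B$ contains no compact hypersurface.
\end{lem}

\begin{proof}
Suppose that $H$ is a compact irreducible hypersurface, and let $\tilde H$ be its preimage in $\tilde B\times\tM$. Since $\rho$ is bounded on the image of $H$ in $W$, there is an $R$ such that
\begin{equation}\label{BOUNDED}
d(\tilde\nu(b),y)\leq R\qquad\text{for all }(b,y)\in\tilde H.
\end{equation}
No fibre of $W_B\to B$ lies in $H$, because $\tM$ is noncompact. So the nonempty fibres of $H\to B$ are compact curves. As $\dim H=\dim B+1$, the map $H\to B$ is surjective.

It follows that $\tilde B$ is the union of the closed analytic subsets
$$\{b\in\tilde B:\ \{b\}\times C\subset\tilde H\},$$
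where $C$ runs over the compact irreducible curves of $\tM$. There are only countably many such curves, so one of these subsets is all of $\tilde B$. By \eqref{BOUNDED}, $\tilde\nu(\tilde B)$ lies within distance $R$ of the corresponding curve $C$. Since $\tilde\nu$ is proper, $\tilde B$ is compact, a contradiction.
\end{proof}

\subsection{The square of the tautological class}

\begin{prop}\label{SQUARE}
For every nef line bundle $S$ on $P$ we have $\xi^2\cdot S\geq0$.
\end{prop}

\begin{proof}
Let $V$ be the blow-up of $W$ along $\Delta$, and let $D$ be the exceptional divisor. Then $D\cong P$ and $\ocal_V(-D)|_D=\xi$. Every line bundle on $P$ is the product of a power of $\xi$ and a pull-back from $M$, so $S$ extends to $V$.

By Lemma \ref{NOCOMPACT} with $B=M$, the only compact irreducible hypersurface of $V$ is $D$. Proposition \ref{CUBE} with $n=3$ gives $\xi^2\cdot S=S\cdot D^3\geq0$.
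\end{proof}

\subsection{Curves with noncompact lifts}

\begin{prop}\label{TWIST}
Let $\nu:B\to M$ be a nonconstant map from a smooth connected projective curve such that $\tilde B$ is noncompact. Then $\nu^*(\Omega\otimes K)$ is nef.
\end{prop}

\begin{proof}
The hypothesis is preserved when $B$ is replaced by a finite cover. So it suffices to consider an exact sequence of vector bundles
$$0\to Q'\to\nu^*\Omega\to Q\to0,$$
with $Q$ and $Q'$ of rank one, and to prove that $\deg Q+\deg\nu^*K\geq0$.

The diagonal defines a section of the threefold $W_B$ over $B$. Let $\mfrak$ be its ideal sheaf, so that $\mfrak/\mfrak^2=\nu^*\Omega$. Let $\jcal\subset\mfrak$ be the preimage of $Q'$. Near any point of the section there are coordinates $(t,u,v)$ in which
$$\mfrak=(u,v),\qquad\jcal=(u,v^2).$$
In particular $\jcal/\mfrak\jcal$ is a vector bundle of rank two on $B$. Its subbundle $\mfrak^2/\mfrak\jcal$ is $S^2(\nu^*\Omega)/(Q'\cdot\nu^*\Omega)=Q^{\otimes2}$, and the quotient is $\jcal/\mfrak^2=Q'$. Hence
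\begin{equation}\label{DEG}
\deg(\jcal/\mfrak\jcal)=2\deg Q+\deg Q'=\deg Q+\deg\nu^*K.
\end{equation}

Let $V$ be the blow-up of $W_B$ along $\jcal$, and let $D$ be its exceptional Cartier divisor. Since $\jcal$ is locally generated by a regular sequence, $D$ is a $\PP^1$-bundle over the double curve defined by $\jcal$. Its support $G$ is the ruled surface of rank one quotients of $\jcal/\mfrak\jcal$. Moreover $[D]=2[G]$, and $\ocal_V(-D)|_G$ is the tautological quotient bundle. Therefore
\begin{equation}\label{DCUBE}
D^3=2\,\big(\ocal_V(-D)|_G\big)^2=2\deg(\jcal/\mfrak\jcal).
\end{equation}

By Lemma \ref{NOCOMPACT}, $G$ is the only compact irreducible hypersurface of $V$. Proposition \ref{CUBE} with $n=2$ gives $D^3\geq0$. The result follows from \eqref{DEG} and \eqref{DCUBE}.
\end{proof}

\subsection{Curves with compact lifts}

\begin{lem}\label{COMPACT}
Suppose that $M$ contains no rational curve of canonical degree at most $4$. Then the conclusion of Proposition \ref{TWIST} also holds when $\tilde B$ is compact.
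\end{lem}

\begin{proof}
Let $C=\tilde\nu(\tilde B)$, a compact irreducible curve in $\tM$, and let $\iota:C'\to\tM$ be its normalization. The finite cover $\tilde B$ of $B$ maps onto $C'$. So it is enough to prove that $\iota^*(\Omega\otimes K)$ is nef.

Let $g$ be the genus of $C'$, let $g+\delta$ be the arithmetic genus of $C$, and put $k=K\cdot C$. Let $r$ be the number of zeros of $d\iota$, counted with multiplicity. A branch of multiplicity $m$ contributes $m-1$ to $r$ and at least $m(m-1)/2$ to $\delta$. Thus $r\leq\delta$.

Lemma \ref{INFINITE}, applied to a fibre of $p$, shows that $H^0(\tM,\tilde L^N)$ is infinite dimensional. Hence $C^2\leq0$ by Lemma \ref{NEG}. The adjunction formula now gives
\begin{equation}\label{ADJ}
k=2g-2+2\delta-C^2\geq2g-2+2r.
\end{equation}

The image of $\iota^*\Omega\to\Omega_{C'}$ is a line bundle of degree $2g-2-r$. Its kernel has degree $k-(2g-2-r)$, which is nonnegative by \eqref{ADJ}. An extension of line bundles of nonnegative degree is nef. It therefore remains to check that
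$$k\geq0\qquad\text{and}\qquad k+2g-2-r\geq0.$$
If $g\geq1$, both inequalities follow from \eqref{ADJ}.

If $g=0$, then $C'$ is an \'etale cover of the normalization of $\nu(B)$, so this cover is an isomorphism. Thus $\nu(B)$ is a rational curve of canonical degree $k$, and $k\geq5$ by hypothesis. By \eqref{ADJ}, $r\leq k/2+1$. The integer $k-2-r$ is then at least $k/2-3>-1$, so it is nonnegative.
\end{proof}

The proof shows that the hypothesis can be weakened, here and in Theorems \ref{SEVERI} and \ref{REID}. It is enough that $K\cdot C\geq r+2$ for every rational curve $C\subset M$, where $r$ counts the zeros of the differential of its normalization. For an immersed rational curve this reads $K\cdot C\geq2$.

\subsection{Completing the proof of Theorem \ref{SEVERI}}
By Proposition \ref{TWIST} and Lemma \ref{COMPACT}, the class $\xi+K$ is nef on $P$. Proposition \ref{SQUARE}, \eqref{CHERN} and Noether's formula give
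$$0\leq\xi^2\cdot(\xi+K)=2K^2-c_2=3\,(K^2-4\chi).$$
This proves the theorem. \qed

\section{Reid's conjecture: Proof of Theorem \ref{REID}}

We use the $\Gamma$-reduction of Campana \cite{Ca}, which is the Shafarevich map of Koll\'ar \cite{K}. It is an almost holomorphic map $f:M\dashrightarrow T$ with connected fibres. The fundamental group of its general fibre has finite image in $\Gamma$. The dimension of $T$ is $0$ exactly when $\Gamma$ is finite, and it is $2$ exactly when $\Gamma$ is generically large.

\begin{proof}
Since $K^2<4\chi$, Theorem \ref{SEVERI} rules out $\dim T=2$. If $\dim T=0$, then $\Gamma$ is finite.

Suppose that $\dim T=1$. An almost holomorphic map from a surface to a curve is holomorphic, so $f$ is a fibration. Let $F$ be a general fibre, and give $T$ the orbifold structure defined by the multiple fibres. The standard exact sequence
$$\pi_1(F)\to\Gamma\to\pi_1^{\rm orb}(T)\to1$$
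shows that $\Gamma$ is an extension of $\pi_1^{\rm orb}(T)$ by the image of $\pi_1(F)$, which is finite.
\end{proof}

\section{Application to aspherical surfaces: Proof of Theorem \ref{ASPH}}

\begin{proof}
A compact curve in the K\"ahler manifold $\tM$ has positive area, so its homology class is nonzero. Since $\tM$ is contractible, it is noncompact and has no compact curves. Thus $\Gamma$ is generically large. A rational curve in $M$ would lift to $\tM$, so there is none. Theorem \ref{SEVERI} gives $e=c_2\leq2K^2$.

Since $M$ has no rational curves, $K$ is nef. Hence $0\leq K^2\leq3e$: in the case of general type this is the Bogomolov--Miyaoka--Yau inequality, and otherwise $K^2=0$ and $e\geq0$ \cite{BHPV}. The signature formula $3\tau=K^2-2e$ now yields
$$-\frac e2\leq\tau\leq\frac e3,$$
and the theorem follows.
\end{proof}

\end{document}
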